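\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mdframed}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Test}{\mathsf{Test}}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1.}}

\title{Local Computation of Maximal Independent Set\\ with $O(\Delta^3\log n)$ Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Maximal Independent Set (MIS) has a Local Computation Algorithm (LCA) with query complexity $O(\Delta^3\log n)$, with high probability, on graphs with $n$ vertices and maximum degree $\Delta$. It reads the adjacency lists of only $O(\Delta^2\log n)$ vertices. The best previous bound, due to Ghaffari (FOCS 2022), was $\Delta^{C}\log n$ for a large unspecified constant $C$. Our LCA is the classical recursive simulation of randomized greedy MIS, with caching. We prove that, from every vertex of every graph, it explores $O(\Delta^2)$ vertices in expectation, with an exponential tail, and that this expectation bound is tight. A polynomial bound for this procedure was previously known only on trees. We also prove that every LCA for MIS needs $\Omega(\Delta^{3/2})$ queries, which rules out a linear dependence on $\Delta$.
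\end{abstract}

\section{Introduction and Related Work}
A local computation algorithm gives access to one solution of a problem on a huge input, a piece at a time, and inspects very little of the input for each piece. Maximal Independent Set (MIS) has been the main test case for such algorithms since they were defined. Its query complexity is now known to be polynomial in the maximum degree, and this paper concerns the exponent of that polynomial. We start with the model and the earlier results.

\subsection{Background: Prior Work and Model}

\paragraph{Local Computation Algorithms} We use the model of Rubinfeld et al.~\cite{RTVX11} and Alon et al.~\cite{ARVX12}, with the conventions of \cite{Gha22}. The input is a graph with $n$ vertices and maximum degree at most $\Delta$. A \emph{query} $(u,i)$ reveals entry $i$ of the adjacency list of $u$, or reports that the list is shorter. A Local Computation Algorithm (LCA) for MIS is \emph{questioned} about a vertex and must say whether it belongs to the MIS. Different questions share a random string and nothing else, and their answers must describe a single MIS. The cost is the number of queries per question. Earlier work falls into two groups.

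\paragraph{Category I (Simulating Randomized Greedy)} Randomized Greedy MIS (RGMIS) scans the vertices in a uniformly random order and selects each one that has no selected neighbor. Nguyen and Onak~\cite{NO08} simulated it by recursing on earlier neighbors, with $2^{O(\Delta)}$ calls in expectation. They also proposed to prune the recursion, by trying the earlier neighbors in order and stopping at the first selected one, and conjectured that this is much faster. Yoshida, Yamamoto, and Ito~\cite{YYI09} proved that the pruned recursion makes $O(\Delta)$ calls in expectation from a \emph{random} vertex; see \cite{DMM26} for a simpler proof.

Much less is known about a \emph{given} vertex. Kapralov et al.~\cite{KMNT20} showed that the expected number of calls can be $\Delta^{2-o(1)}$. Very recently, Dalirrooyfard, Makarychev, Mitrovi\'c, and Ramachandran~\cite{DMMR26} bounded it by $\poly(\Delta)$ when the graph is a tree. For general graphs, the best bound in terms of $\Delta$ has remained exponential. The \emph{depth} of the recursion is $O(\log n)$ with high probability, by a result of Mitrovi\'c and Sheu~\cite{MS26} that builds on \cite{BFS12,FN18}.

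\paragraph{Category II (Guarantees For All Vertices)} The first LCAs whose query bound holds at all vertices with high probability\footnote{That is, with probability at least $1-n^{-c}$, where the constant $c$ may be chosen freely.} had at least exponential dependence on $\Delta$ \cite{RTVX11,ARVX12,RV16}. Up to $\poly(\log n)$ factors, the bound then fell to $\Delta^{O(\log^2\Delta)}$~\cite{LRY17}, to $\Delta^{O(\log \Delta)}$~\cite{Gha16}, and to $\Delta^{O(\log\log\Delta)}$~\cite{GU19}. Ghaffari~\cite{Gha22} obtained the current record: for each vertex, $\poly(\Delta)\log(1/\eps)$ queries suffice with probability $1-\eps$. His LCA simulates a specially designed distributed algorithm and then solves the components that it leaves undecided. The exponent was not optimized. The constants suggested in the proof give a value above $10^{12}$, and the bound on the size of an undecided component is already $O(\Delta^4\log n)$. Ghaffari asked how far the dependence on $\Delta$ can be reduced, and named linear and quadratic as possible targets.

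\begin{center}
\emph{For which exponents $\alpha$ does MIS have an LCA with $O(\Delta^\alpha\log n)$ queries?}
\end{center}

\paragraph{Side Remark} For very small degrees, the deterministic LCA of Even, Medina, and Ron~\cite{EMR18} is preferable: it depends on $n$ only through $\log^* n$, though superexponentially on $\Delta$. As for lower bounds, non-adaptive LCAs for MIS need $\Delta^{\Omega(\log\Delta/\log\log\Delta)}$ queries~\cite{ABGS25}, and superlinear bounds hold for near-maximum matchings~\cite{BRR23}. We know of no earlier superlinear bound for unrestricted LCAs for MIS.

\subsection{Our Contribution}
We show that $\alpha=3$ is achievable.

\begin{theorem}\label{thm:main}
There is an LCA whose answers always form an MIS, namely the output of RGMIS, with the following guarantee. For every graph, every vertex $v$, and every $\eps\in(0,1/2]$, with probability at least $1-\eps$, the question about $v$ is answered by reading the adjacency lists of $O(\Delta^2\log(1/\eps))$ vertices, and thus with $O(\Delta^3\log(1/\eps))$ queries. In particular, each question takes $O(\Delta^3)$ queries in expectation, and with high probability every question takes $O(\Delta^3\log n)$ queries. A variant that uses $O(\Delta^3\log^2 n)$ random bits is also always correct and satisfies the last bound.
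\end{theorem}

The algorithm is the pruned recursion of \cite{NO08,YYI09}, in which the result of each call is cached for the duration of the question. What is new is the analysis. It confirms the conjecture of Nguyen and Onak at every vertex of every graph, for the cached recursion. On a tree no call is ever repeated, so it also improves the $\poly(\Delta)$ bound of \cite{DMMR26} to $O(\Delta^2)$. This is optimal up to a constant factor (Lemma~\ref{lem:tight}). We do not bound the number of repeated calls that the uncached recursion makes on general graphs.

Running the LCA on the line graph gives the same bounds for deciding whether an edge belongs to a maximal matching. Our second result says that no $\alpha<3/2$ is achievable.

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that for all large $\Delta$, the following holds for some $n=\Theta(\Delta^{12})$. Suppose that on every $n$-vertex graph of maximum degree at most $\Delta$, the answers of an LCA form an MIS with probability at least $0.999$. Then, for some such graph and some vertex, the LCA makes more than $c\Delta^{3/2}$ queries with probability at least $0.001$.
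\end{theorem}

So a linear dependence on $\Delta$ is impossible, even with $\poly(\log n)$ factors, and a quadratic dependence is achieved if one counts adjacency lists. If one counts single entries, as \cite{Gha22} does, the best exponent lies in $[3/2,3]$. We leave open whether it is at most $2$.

\subsection{A High-Level Outline of Our Method}
Run RGMIS in continuous time, with a Poisson clock at each vertex, and call a vertex \emph{alive} until it or a neighbor is selected. Let $S_s$ be the set of vertices that the recursion explores and that are alive at time $s$. As $s$ decreases, this set grows into the whole explored set. We show, in an averaged sense, that $|S_s|=O(1/s^2)$. Little growth is possible below time $1/\Delta$, and this gives the bound $O(\Delta^2)$.

The set grows quickly only if it has many alive neighbors. But a set with many alive neighbors is unlikely to stay alive, as any of them may be selected. This tension is familiar from \cite{BFS12,FN18,DMMR26,MS26}, where it is applied to single vertices and along paths. We apply it to the whole set $S_s$ at once. The survival estimate for a fixed set is valid in every graph, so cycles and overlapping neighborhoods need no special treatment.

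The difficulty is that $S_s$ is not a fixed set. We therefore take a weighted union bound over all possible explorations. The weights come from a second experiment, in which all vertices that were alive at an earlier time $r$ take part, with their clocks slowed down by the factor $r/s$. This gives one inequality for each pair of times. When these are averaged suitably, their leading terms cancel exactly against the derivative of a potential function. The errors have exponential tails, so no separate treatment of undecided components is needed in the algorithm.

Two of our tools are borrowed. Likelihood ratios for the explored part of a Poisson process are standard in the theory of stopping sets (see, e.g., \cite{Zuy99}). Weighting connected sets by their percolation probabilities is the classical way of counting lattice animals~\cite{Kes82}.

\subsection{Preliminaries}
\paragraph{Notations} The graph $G=(V,E)$ is finite and simple, and $\Delta\ge1$. For $B\subseteq V$, let $\Gamma^+(B)$ consist of $B$ and all neighbors of vertices of $B$. We write $\Gamma^+(u)$ for $\Gamma^+(\{u\})$.

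\paragraph{Tame Random Variables} A random variable $\xi\ge0$ is \emph{$c$-tame} if $\E[e^{\xi/c}]\le2$. It is \emph{tame} if it is $c$-tame for an absolute constant $c$, independent of the graph, the vertex, and $\Delta$. By convexity, the sum of a $c$-tame and a $c'$-tame variable is $(c+c')$-tame. Likewise, by Jensen's inequality, the integral of a jointly measurable family of $c$-tame variables against a deterministic measure of mass $m$ is $cm$-tame. Neither fact requires independence.

\paragraph{The Mecke Equation} Let $\omega$ be a Poisson process whose intensity measure $\lambda$ is finite and has no atoms. The multivariate Mecke equation \cite[Theorem 4.4]{LP17} states that for every $k$ and every measurable $h\ge 0$,
\[
\E\Big[\sum_{\sigma\subseteq\omega,\ |\sigma|=k}h(\sigma,\omega\setminus\sigma)\Big]
=\frac1{k!}\int \E\big[h(\{y_1,\dots,y_k\},\omega)\big]\,\lambda(dy_1)\cdots\lambda(dy_k).
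\]

\section{The Algorithm}
Section~\ref{sec:alg} recalls the recursion and places it in continuous time. Section~\ref{sec:obs} describes the set that it explores, and Section~\ref{sec:analysis} bounds the size of this set. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:complete}.

\subsection{The Recursive Greedy Algorithm}\label{sec:alg}
The shared randomness gives each vertex $u$ a \emph{rank} $\rho(u)$, so that the order of the ranks is uniformly random. Let $I$ be the output of RGMIS for this order.

\medskip
\begin{mdframed}
\textbf{Procedure $\Test(u)$.}
\begin{itemize}
\item \textbf{Step 1:} If $\Test(u)$ was already evaluated during the current question, return the cached answer.
\item \textbf{Step 2:} Read the adjacency list of $u$. Call $\Test(w)$ on the neighbors $w$ with $\rho(w)<\rho(u)$, in increasing order of rank, and stop as soon as a call returns YES.
\item \textbf{Step 3:} The answer is NO if some call returned YES, and YES otherwise. Cache it and return it.
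\end{itemize}
\end{mdframed}
\medskip

By induction on the rank, $\Test(u)$ returns YES exactly when $u\in I$. From now on we fix the questioned vertex $v$. Let $Q$ be the set of \emph{explored} vertices, that is, those on which $\Test$ is called during $\Test(v)$, including $v$.

\paragraph{The Continuous-Time View} For the analysis, give each vertex an independent Poisson clock of rate $1$ on $(0,\infty)$. A \emph{ring} is a pair $(u,t)$ such that the clock of $u$ rings at time $t$. Let $\rho(u)$ be the time of the first ring of $u$. Almost surely all ring times are distinct, and the order of the ranks is uniform.

RGMIS is then the following \emph{greedy process}. Initially all vertices are alive. When the clock of an alive vertex $w$ rings, $w$ joins $I$ and all alive vertices of $\Gamma^+(w)$ die. Let $\tau(u)\le\rho(u)$ be the time at which $u$ dies, and let $A_t=\{u:\tau(u)>t\}$ be the alive set. Let $\F_t$ be the $\sigma$-field generated by the rings up to time $t$. Later rings of a clock never affect the process. We keep them because they make the formulas below exact.

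\subsection{Observations regarding the explored set}\label{sec:obs}
Fix $T=9$. We define an exploration that starts from an arbitrary set of vertices and uses an arbitrary set of rings up to time $T$.

\paragraph{Explorations and Traces} Let $s\in[0,T]$ and $W\subseteq V$, and let $\omega\subseteq V\times(s,T]$ be a finite set of rings with distinct times. Run the greedy process from time $s$, with all of $V$ alive, using only the rings in $\omega$. Let $\tau^\omega(u)$ be the time at which $u$ dies in this run, or $T$ if it does not die. Let $R(W,\omega)$ be the smallest superset of $W$ that obeys the following rule:
\begin{quote}
if $u$ is in the set, $w\in\Gamma^+(u)$, $(w,t)\in\omega$, and $t\le\tau^\omega(u)$, then $w$ is in the set.
\end{quote}
The \emph{scanned region} is
\[
Z(W,\omega)=\bigcup_{u\in R(W,\omega)}\Gamma^+(u)\times(s,\tau^\omega(u)],
\]
and the \emph{trace} of $\omega$ from $W$ is $\omega\cap Z(W,\omega)$. Thus $R(W,\omega)$ consists of $W$ and the vertices that occur in the trace. An exploration depends only on what it scans:

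\begin{claim}\label{clm:stop}
Let $Z=Z(W,\omega)$. If $\omega'\cap Z=\omega\cap Z$, then $R(W,\omega')=R(W,\omega)$ and $Z(W,\omega')=Z$.
\end{claim}
\begin{proof}
We first show that $\tau^\omega=\tau^{\omega'}$ on $R(W,\omega)$. Go through the times $t$ that occur in $\omega\cup\omega'$ in increasing order. Suppose that just before $t$, the same vertices of $R(W,\omega)$ are alive in both runs, and let $u$ be one of them. Then $t\le\tau^\omega(u)$, so $\Gamma^+(u)\times\{t\}\subseteq Z$. Hence a pair $(w,t)$ with $w\in\Gamma^+(u)$ belongs to both $\omega$ and $\omega'$ or to neither. If it belongs to both, then $w\in R(W,\omega)$, so $w$ has the same status in both runs just before $t$. Therefore $u$ dies at time $t$ in both runs or in neither, which completes the induction.

It follows that at each $u\in R(W,\omega)$, the rule scans the same part of $Z$ for $\omega$ and for $\omega'$, and finds the same rings there. So the two explorations coincide.
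\end{proof}

\paragraph{The Actual Exploration} Let $C$ be the vertex set of the component of $v$ in $G[A_T]$, with $C=\emptyset$ if $v\notin A_T$. For $s\in[0,T]$, define
\[
W_s=A_s\cap\big(\{v\}\cup\Gamma^+(C)\big),\qquad
\omega_s=\{\text{rings }(w,t): w\in A_s,\ s<t\le T\}.
\]
Finally, let $S_0=R(W_0,\omega_0)$ and $S_s=S_0\cap A_s$.

\begin{claim}\label{clm:contain}
We have $Q\subseteq S_0$.
\end{claim}
\begin{proof}
If $\Test(u)$ calls $\Test(w)$, then $\rho(w)\le\tau(u)$. Indeed, $\tau(u)=\rho(u)$ if $u\in I$, and otherwise $\tau(u)$ is the rank of the neighbor at which Step 2 stops.

Consider a chain of calls $v=u_0,u_1,\dots,u_m$. The ranks decrease along it. Let $j$ be the largest index with $\rho(u_j)>T$, or $0$ if there is none. For $i<j$ we have $\tau(u_i)\ge\rho(u_{i+1})>T$. So $u_0,\dots,u_{j-1}\in C$ and $u_j\in W_0$. For $j\le i<m$ we have $\rho(u_{i+1})\le\min\{\tau(u_i),T\}=\tau^{\omega_0}(u_i)$, so the rule adds $u_{j+1},\dots,u_m$ in turn.
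\end{proof}

\begin{claim}\label{clm:restart}
For every $s\in[0,T]$, we have $R(W_s,\omega_s)=S_s$. Moreover, for all but finitely many $t\in(s,T]$, we have $\{w:(w,t)\in Z(W_s,\omega_s)\}=\Gamma^+(S_t)$.
\end{claim}
\begin{proof}
Vertices outside $A_s$ do not affect the greedy process after time $s$, and they have no rings in $\omega_s$. Hence $\tau^{\omega_s}(u)=\min\{\tau(u),T\}$ for $u\in A_s$. The set $R(W_s,\omega_s)$ is contained in $A_s$, and each application of the rule that builds it is also valid for $S_0$. So $R(W_s,\omega_s)\subseteq S_s$.

For the converse, use induction on the order in which vertices are added to $S_0$. A vertex $w\in S_s\setminus W_s$ is added because of an earlier vertex $u$ and a ring $(w,t)$ with $t\le\min\{\tau(u),T\}$. As $w\in A_s$, its clock has not rung by time $s$, so $t>s$. Thus $(w,t)\in\omega_s$ and $u\in S_s$, and the rule adds $w$ to $R(W_s,\omega_s)$ as well.

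The second statement holds because $\{u\in S_s:\tau(u)\ge t\}=S_t$ unless $t$ is a ring time.
\end{proof}

\subsection{Analysis of the Recursive Greedy Algorithm}\label{sec:analysis}

\subsubsection{Terminology}
For $r,s\in[0,T]$, we use the following random quantities.
\begin{itemize}
\item \textbf{Alive neighborhood:} $X(r,s)=|A_r\cap\Gamma^+(S_s)|$.
\item \textbf{Scanned volume:} $Y(r,s)=\int_s^T X(r,t)\,dt$. By Claim~\ref{clm:restart}, this is the total length of the part of $Z(W_s,\omega_s)$ that belongs to vertices of $A_r$.
\item \textbf{Rings found:} $K(s)$ is the size of the trace of $\omega_s$ from $W_s$.
\item \textbf{Neighborhood of the last component:} $x(r)=|A_r\cap\Gamma^+(C)|$.
\end{itemize}
The functions $X$, $Y$, and $x$ are nonincreasing in $r$. Since $S_T=W_T=C$, we have $X(r,T)=x(r)$ and $x(T)=|C|$, while $Y(r,T)=K(T)=0$. Claim~\ref{clm:restart} also gives
\begin{equation}\label{eq:size}
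|S_s|\le|W_s|+K(s)\le1+x(s)+K(s).
\end{equation}

\paragraph{Intuitive Discussion} As the clocks have rate $1$, we expect $|S_s|\approx K(s)\approx Y(s,s)$. On a regular tree of high degree, an alive vertex has about $1/r$ alive neighbors at time $r$. This suggests $X(r,s)\approx|S_s|/r$, and then $|S_s|$ is proportional to $1/s^2$. For these values and $p=r/s$, the left side of Lemma~\ref{lem:key} below is zero. The lemma says that in every graph it is at most a small error. We do not use this heuristic in the proofs, except to choose $p$.

\subsubsection{Key Lemmas}
The first claim concerns the rings before time $s$, and the second concerns the rings after time $s$.

\begin{claim}\label{clm:survive}
For every fixed $B\subseteq V$ and all $r\le s$,
\[
\E\Big[\one[B\subseteq A_s]\exp\Big(\int_r^s|A_t\cap\Gamma^+(B)|\,dt\Big)\,\Big|\,\F_r\Big]=\one[B\subseteq A_r].
\]
\end{claim}
\begin{proof}
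The process $(A_t)$ is a finite Markov chain that moves from $A$ to $A\setminus\Gamma^+(w)$ at rate $1$ for each $w\in A$. Its generator maps $f(A)=\one[B\subseteq A]$ to $-|A\cap\Gamma^+(B)|\,f(A)$. Therefore $f(A_s)\exp(\int_r^s|A_t\cap\Gamma^+(B)|\,dt)$ has zero drift in $s$. It is bounded on bounded time intervals, so it is a martingale.
\end{proof}

Fix $s$ and $W$. Call a finite set $\sigma\subseteq V\times(s,T]$ with distinct times \emph{closed} if it is its own trace from $W$. For such a set, write $R_\sigma=R(W,\sigma)$ and $Z_\sigma=Z(W,\sigma)$, and let $z_\sigma(B)$ be the total length of $Z_\sigma\cap(B\times(s,T])$. These objects involve no randomness. The notation $\int\cdot\,d\sigma$ means that we sum over $k\ge0$ and $w_1,\dots,w_k\in V$, and integrate over those $s<t_1<\dots<t_k\le T$ for which $\sigma=\{(w_i,t_i):i\le k\}$ is closed.

\begin{claim}\label{clm:density}
Fix $B\subseteq V$ and $p>0$. Let $\omega$ consist of the rings, during $(s,T]$, of independent Poisson clocks of rate $p$ at the vertices of $B$. Then the trace $\sigma$ of $\omega$ from $W$ is closed, satisfies $R(W,\omega)=R_\sigma$ and $Z(W,\omega)=Z_\sigma$, and has probability density
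\[
\one\big[\sigma\subseteq B\times(s,T]\big]\;p^{|\sigma|}\,e^{-p\,z_\sigma(B)}
\]
with respect to $d\sigma$. In particular, this expression integrates to $1$.
\end{claim}
\begin{proof}
The first two assertions are Claim~\ref{clm:stop} with $\omega'=\sigma$. Conversely, if $\sigma$ is closed and $\omega\cap Z_\sigma=\sigma$, then the same claim, applied to $\sigma$ and $\omega$, shows that $\omega$ has trace $\sigma$. So the trace is the unique closed $\sigma\subseteq\omega$ for which $\omega\setminus\sigma$ avoids $Z_\sigma$. For measurable $f\geq 0$, apply the Mecke equation to
$h(\sigma,\omega')=f(\sigma)\,\one[\sigma\text{ is closed}]\,\one[\omega'\cap Z_\sigma=\emptyset]$ and sum over $k$. The formula follows, since $\omega$ avoids a fixed region $Z_\sigma$ with probability $e^{-p\,z_\sigma(B)}$.
\end{proof}

Together, the two claims give the only probabilistic estimate that we need.

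\begin{lemma}\label{lem:key}
Fix $0\le r\le s\le T$, $p>0$, and $a>0$. There is a $2$-tame random variable $\xi$ such that
\[
\int_r^sX(t,s)\,dt+K(s)\ln p+Y(s,s)-p\,Y(r,s)\;\le\; x(s)\ln\Big(1+\frac2a\Big)+a\,x(r)+\xi .
\]
Moreover, $\xi$ is jointly measurable in the outcome and the parameters $r,s,p,a$.
\end{lemma}
\begin{proof}
We first consider a fixed starting set, and then account for the choice of $W_s$.

\paragraph{A Fixed Starting Set} Fix $W\subseteq V$. Let $\sigma$ be the trace of $\omega_s$ from $W$, and define
\[
\Lambda_W=\one[W\subseteq A_s]\;p^{|\sigma|}\exp\Big(\int_r^s|A_t\cap\Gamma^+(R_\sigma)|\,dt+z_\sigma(A_s)-p\,z_\sigma(A_r)\Big).
\]
Given $\F_s$, the set $\omega_s$ comes from independent clocks of rate $1$ at the vertices of $A_s$. We apply Claim~\ref{clm:density} to these clocks. The factor $e^{-z_\sigma(A_s)}$ in the density cancels $e^{z_\sigma(A_s)}$, and the two indicators combine into $\one[R_\sigma\subseteq A_s]$. Hence
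\[
\E[\Lambda_W\mid\F_s]=\int\one[R_\sigma\subseteq A_s]\exp\Big(\int_r^s|A_t\cap\Gamma^+(R_\sigma)|\,dt\Big)\,p^{|\sigma|}e^{-p\,z_\sigma(A_r)}\,d\sigma .
\]
Inside this integral, $R_\sigma$ is a fixed set and $z_\sigma(A_r)$ is $\F_r$-measurable. So Tonelli's theorem and Claim~\ref{clm:survive} give
\begin{equation}\label{eq:lambda}
\E[\Lambda_W\mid\F_r]=\int\one[R_\sigma\subseteq A_r]\;p^{|\sigma|}e^{-p\,z_\sigma(A_r)}\,d\sigma\le1 .
\end{equation}
The last inequality is Claim~\ref{clm:density} for clocks of rate $p$ at the vertices of $A_r$.

\paragraph{The Actual Starting Set} Let $q=a/(a+2)$, so that $1/q=1+2/a$ and $1-q\ge e^{-a/2}$. We define a probability distribution $\mu$ on subsets of $V$, depending only on $A_r$, by the following experiment. With probability $1/3$ each, output $\emptyset$ or $\{v\}$. Otherwise, mark $v$, mark each vertex of $A_r\setminus\{v\}$ independently with probability $q$, and let $C'$ be the component of $v$ among the marked vertices. Output $C'$ together with a fresh sample of $(A_r\cap\Gamma^+(C'))\setminus C'$ that contains each vertex independently with probability $q$.

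We claim that in every outcome of the clocks,
\begin{equation}\label{eq:prior}
\mu(W_s)\ge\tfrac13\,q^{x(s)}e^{-a\,x(r)} .
\end{equation}
If $C=\emptyset$, then $W_s$ is $\emptyset$ or $\{v\}$, and this is clear. Otherwise, $C$ is a connected subset of $A_r$ that contains $v$, and $W_s=A_s\cap\Gamma^+(C)$. In the third case of the experiment, $C'=C$ has probability $q^{|C|-1}(1-q)^{x(r)-|C|}$. Given this, the output is $W_s$ with probability $q^{x(s)-|C|}(1-q)^{x(r)-x(s)}$. The product is at least $q^{x(s)}(1-q)^{2x(r)}$, which proves \eqref{eq:prior}.

Since $\mu$ is $\F_r$-measurable, \eqref{eq:lambda} yields
\[
\E[\mu(W_s)\Lambda_{W_s}]\le\sum_W\E[\mu(W)\Lambda_W]\le\E\Big[\sum_W\mu(W)\Big]=1 .
\]
By Claim~\ref{clm:restart}, $\ln\Lambda_{W_s}$ is exactly the left side of the lemma. Let $\xi$ be the positive part of $\ln\Lambda_{W_s}-x(s)\ln(1/q)-a\,x(r)$. By \eqref{eq:prior}, $e^\xi\le1+3\mu(W_s)\Lambda_{W_s}$. Thus $\E[e^\xi]\le4$, and so $\E[e^{\xi/2}]\le2$. Measurability is clear from the formula for $\xi$.
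\end{proof}

\subsubsection{Proof of the Main Statement}
We treat the times after $T$, the times before $T$, and finally the times below roughly $1/\Delta$. Twice we will use the integral
\begin{equation}\label{eq:integral}
\int_0^\infty\ln\Big(1+\frac2r\Big)\frac{dr}{2\sqrt r}=\int_0^\infty\ln\Big(1+\frac2{y^2}\Big)dy=\pi\sqrt2<\frac92 .
\end{equation}

\begin{lemma}\label{lem:late}
The variable $M=\int_0^T\sqrt r\,x(r)\,dr$ is tame, and $|C|\le M/18$.
\end{lemma}
\begin{proof}
As $x$ is nonincreasing, $M\ge\frac23T^{3/2}x(T)=18|C|$. Lemma~\ref{lem:key} with $s=T$, $p=1$, and $a=r$ gives
\[
\int_r^Tx(t)\,dt\le|C|\ln(1+2/r)+r\,x(r)+\xi_r\qquad\text{for }0<r\le T.
\]
Integrate this over $(0,T]$ against $dr/(2\sqrt r)$, a measure of mass $3$. The left side becomes $M$. By \eqref{eq:integral}, we get $M\le\frac92|C|+\frac12M+\bar\xi\le\frac34M+\bar\xi$, where $\bar\xi$ is $6$-tame. Since $M$ is finite, $M\le4\bar\xi$.
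\end{proof}

\begin{lemma}\label{lem:potential}
There is a tame variable $\Xi$ such that $\int_s^T|S_t|\,dt\le\Xi/s$ for all $s\in(0,T]$.
\end{lemma}
\begin{proof}
We use the potential
\[
\Phi(s)=\int_0^s\sqrt{rs}\;Y(r,s)\,dr .
\]
It satisfies $\Phi(T)=0$. Since $Y$ is nonincreasing in $r$,
\begin{equation}\label{eq:philower}
\Phi(s)\ge\tfrac23s^2\,Y(s,s).
\end{equation}
In any fixed outcome, $X$ is constant on the cells of a finite grid. So $\Phi$ is continuous and piecewise smooth on $(0,T]$, and at all but finitely many points,
\begin{equation}\label{eq:derivative}
-\Phi'(s)=\int_0^s\sqrt{rs}\;X(r,s)\,dr-s\,Y(s,s)-\frac{\Phi(s)}{2s}.
\end{equation}

\paragraph{Bounding the Alive Neighborhood} For $0<r\le s$, Lemma~\ref{lem:key} with $p=r/s$ and $a=r$ gives
\[
\int_r^sX(t,s)\,dt\le K(s)\ln\frac sr-Y(s,s)+\frac rs\,Y(r,s)+x(s)\ln\Big(1+\frac2r\Big)+r\,x(r)+\xi_{r,s}.
\]
Integrate over $r\in(0,s]$ against the measure $\frac12\sqrt{s/r}\,dr$. This measure gives mass $\sqrt{ts}$ to $(0,t]$. The integral of $\ln(s/r)$ is $2s$, and that of $\frac rsY(r,s)$ is $\Phi(s)/(2s)$. Using \eqref{eq:integral}, we obtain
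\[
\int_0^s\sqrt{ts}\;X(t,s)\,dt\le2s\,K(s)-s\,Y(s,s)+\frac{\Phi(s)}{2s}+E_1(s),
\]
where
\[
E_1(s)=\tfrac92\sqrt s\,x(s)+\tfrac12\sqrt s\,M+\int_0^s\xi_{r,s}\cdot\tfrac12\sqrt{s/r}\,dr .
\]
The variable $\int_0^TE_1(s)\,ds$ is tame, by Lemma~\ref{lem:late}. Substituting into \eqref{eq:derivative} cancels the terms $\Phi(s)/(2s)$ and leaves
\begin{equation}\label{eq:cancel}
-\Phi'(s)\le2s\big(K(s)-Y(s,s)\big)+E_1(s).
\end{equation}

\paragraph{Bounding the Rings Found} Let $\eta=\eta(s)=(s/T)^{1/4}\le1$. Apply Lemma~\ref{lem:key} with $r=s$, $p=e^\eta$, and $a=s$, and divide by $\eta$. Since $e^\eta-1\le\eta+\eta^2$, we get
\begin{equation}\label{eq:rings}
K(s)\le(1+\eta)\,Y(s,s)+\frac{E_2(s)}s,\quad\text{where}\quad
E_2(s)=\frac s\eta\Big(x(s)\big(\ln(1+2/s)+s\big)+\xi'_s\Big)
\end{equation}
and $\xi'_s$ is $2$-tame. On $(0,T]$ we have $\ln(1+2/s)+s=O(s^{-1/4})$ and $s/\eta=O(s^{3/4})$. Hence $E_2(s)=O(\sqrt s\,x(s)+\xi'_s)$, and $\int_0^TE_2(s)\,ds$ is tame too.

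\paragraph{Combining the Bounds} By \eqref{eq:cancel}, \eqref{eq:rings}, and \eqref{eq:philower},
\[
-\Phi'(s)\le\frac{3\eta(s)}s\,\Phi(s)+E_1(s)+2E_2(s).
\]
We have $\int_0^T3\eta(s)\,ds/s=12$. Gr\"onwall's inequality, applied backward from $\Phi(T)=0$, shows that for all $s\in(0,T]$,
\[
\Phi(s)\le\Psi:=e^{12}\int_0^T\big(E_1(t)+2E_2(t)\big)\,dt ,
\]
and $\Psi$ is tame. Now \eqref{eq:size}, \eqref{eq:rings}, and \eqref{eq:philower} give $|S_t|\le1+x(t)+3\Psi/t^2+E_2(t)/t$. Therefore
\[
\int_s^T|S_t|\,dt\le T+\frac M{\sqrt s}+\frac{3\Psi}s+\frac1s\int_0^TE_2(t)\,dt\le\frac{T^2+3M+4\Psi}s .
\]
We take $\Xi=T^2+3M+4\Psi$.
\end{proof}

\begin{lemma}\label{lem:explored}
There is an absolute constant $c$ such that $\E\big[\exp\big(|Q|/(c\Delta^2)\big)\big]\le2$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:key} with $r=s=0$, $p=e$, and $a=1$ gives $K(0)\le2Y(0,0)+3x(0)+\xi$ for a tame $\xi$. By \eqref{eq:size},
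\[
|S_0|\le1+4x(0)+2Y(0,0)+\xi .
\]
Let $s=\frac1{4(\Delta+1)}$. Using $S_t\subseteq S_0$ for $t\le s$, and Lemma~\ref{lem:potential} for the remaining times,
\[
Y(0,0)\le(\Delta+1)\int_0^T|S_t|\,dt\le(\Delta+1)\Big(s|S_0|+\frac\Xi s\Big)=\frac{|S_0|}4+4(\Delta+1)^2\,\Xi .
\]
Also, $x(0)\le(\Delta+1)|C|\le(\Delta+1)M/18$ by Lemma~\ref{lem:late}. Rearranging gives
\[
|S_0|\le2+(\Delta+1)M+16(\Delta+1)^2\,\Xi+2\xi .
\]
So $|S_0|/\Delta^2$ is tame, and the lemma follows from Claim~\ref{clm:contain}.
\end{proof}

\subsection{The Complete LCA for MIS}\label{sec:complete}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
The LCA answers a question about $v$ by running $\Test(v)$ with an empty cache. Its answers describe $I$ for every order of the ranks. It reads the list of each vertex of $Q$ once, at a cost of at most $\Delta+1$ queries per list. By Lemma~\ref{lem:explored} and Markov's inequality,
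\[
\Pr\big[\,|Q|>c\Delta^2\ln(2/\eps)\,\big]\le\eps .
\]
This gives the tail bound and the bound on the expectation. The bound for all questions follows by taking $\eps=1/\poly(n)$ and a union bound.

To shorten the random string, we use bounded independence, as in \cite{ARVX12}. Let the ranks be $b$-bit integers, where $b$ is a large constant multiple of $\log n$, and break ties by identifiers. The answers still always form an MIS. If the ranks are fully independent, ties have probability $1/\poly(n)$, and without ties the order is uniform. So for some $q=O(\Delta^3\log n)$, a given question takes more than $q$ queries with probability $1/\poly(n)$. This event is decided by a decision tree that reads at most $q+1$ ranks, namely those of $v$ and of the first $q$ answers. It therefore has the same probability when the ranks are only $(q+1)$-wise independent. Such ranks are obtained by evaluating a random polynomial of degree at most $q$ over $\mathbb F_{2^b}$ at the identifiers. This takes $(q+1)b=O(\Delta^3\log^2n)$ random bits.
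\end{proof}

\section{Lower Bounds}
We first show that our analysis of $\Test$ is tight, and then prove Theorem~\ref{thm:lower}.

\subsection{The Recursive Greedy Algorithm}
The following calculation is in the style of Kapralov et al.~\cite{KMNT20}. It sharpens their nearly quadratic bound to a quadratic one.

\begin{lemma}\label{lem:tight}
For all large $\Delta$, there are a tree of maximum degree at most $\Delta$ and a vertex $v$ such that $\Test(v)$ explores $\Omega(\Delta^2)$ vertices and makes $\Omega(\Delta^3)$ queries, in expectation.
\end{lemma}
\begin{proof}
Let $D\in\{\Delta-2,\Delta-1\}$ be odd. Consider the infinite tree in which $v$ has $\lfloor\sqrt D/8\rfloor$ children, each of them has $(D-1)/2$ children, and every deeper vertex has $D$ children. Take independent uniform ranks in $[0,1]$. The expected number of rank-decreasing paths from a vertex is finite, so the recursion ends almost surely. Calls only go down the tree. Say that a vertex is \emph{accepted} if $\Test$, run on its own subtree, returns YES. Write $h(t)=1+(D-1)t$.

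Let $1-g(t)$ be the probability that the root of a $D$-ary tree is accepted and has rank below $t$. Then $g'=-g^D$ and $g(0)=1$, so $g^{D-1}=1/h$. If this root has rank $t$, the expected number $m(t)$ of vertices explored from it satisfies $m(t)=1+D\int_0^tg^{D-1}m$. Hence $m=h^{D/(D-1)}\ge h$.

A child of $v$ with rank $t$ is accepted with probability $g(t)^{(D-1)/2}=h(t)^{-1/2}$. The expected number of vertices explored from it is at least
$\frac{D-1}2\int_0^th^{-1/2}\,h=\frac13(h(t)^{3/2}-1)$.
Since $\int_0^1h^{-1/2}\le2/\sqrt D$, with probability at least $3/4$ none of its siblings is accepted. So it is called with probability at least $\frac34(1-t)$, independently of the ranks of its descendants. Integrating over $t$ and summing over the children gives $\E[|Q|]=\Omega(\sqrt D\cdot D^{3/2})$.

Cutting the tree at depth $j$ changes nothing unless a call reaches that depth. By monotone convergence, for large $j$ the expected number of explored non-leaves in the finite tree is still $\Omega(\Delta^2)$. All of them except $v$ have degree $\Omega(\Delta)$.
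\end{proof}

\subsection{Arbitrary Local Computation Algorithms}
\paragraph{Intuitive Discussion} Vertices of large cliques are rarely in an MIS. So if a vertex has one neighbor outside the cliques, this neighbor noticeably lowers its chance of being in the MIS. To see that a neighbor lies in a clique, an LCA must encounter some vertex twice, which takes about $\sqrt\Delta$ queries, and there are $\Delta$ neighbors to check. Hiding the relevant edges among dummy neighbors goes back to Parnas and Ron~\cite{PR07}, and the birthday argument is as in Goldreich and Ron~\cite{GR02}.

\paragraph{The Random Graph} Let $d=2k\in\{\Delta-1,\Delta\}$ and $N=k(k+1)d^{10}$. We take three types of \emph{blocks}, whose vertices carry half-edges that we call \emph{stubs}:
\begin{itemize}
\item $N$ \emph{singles}, each a vertex with $d$ stubs;
\item $N$ \emph{pairs}, each an edge with $d-1$ stubs at either end;
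\item $m=(3d-2)d^{10}$ \emph{cliques} on $k+1$ vertices, with $k$ stubs at each vertex.
\end{itemize}
The cliques have $L=(3d-2)N$ stubs in total, and so do the other blocks together. Join these two sets of stubs by a uniformly random bijection, and merge parallel edges. The graph has $n=\Theta(d^{12})$ vertices and maximum degree at most $d$. Assign the identifiers $1,\dots,n$ uniformly at random, and order each adjacency list uniformly at random. Below, $o(1)$ refers to $d\to\infty$.

\begin{claim}\label{clm:bias}
With probability $1-o(1)$, the following holds for every MIS $I$. The fraction of singles that are in $I$ exceeds the fraction of pair vertices that are in $I$ by at least $0.007$.
\end{claim}
\begin{proof}
Fix a set $J$ of clique vertices with at most one vertex per clique. It owns a fraction $\theta\le1/(k+1)$ of the clique stubs. The stubs joined to $J$ form a uniformly random subset of size $\theta L$ of the other side. Call a single or a pair vertex \emph{free} if it has no stub in this subset.

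Suppose first that the subset contains each stub independently with probability $\theta$. A single is then free with probability $y=(1-\theta)^d\ge e^{-2}$, and a pair contains a free vertex with probability $2y-y^2+O(1/d)$. By Hoeffding's inequality, the two corresponding fractions are within $0.001$ of their means, except with probability $e^{-\Omega(N)}$. The most likely size of the subset is $\theta L$, so conditioning on this size multiplies the failure probability by at most $L+1$. As $m\le6N/k$, there are only $(k+2)^m=e^{o(N)}$ choices of $J$. Hence the estimates hold for all $J$ with probability $1-o(1)$.

Now let $J$ be the set of clique vertices of $I$. A single is in $I$ exactly when it is free. A pair has one vertex in $I$ if it contains a free vertex, and none otherwise. So the difference in the claim is at least $y^2/2-0.0015-o(1)\ge0.007$.
\end{proof}

\begin{claim}\label{clm:indist}
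Let $1\le\ell\le d/2$ and $q\le d^2$ be integers. Run a deterministic algorithm with at most $q$ queries, questioned either about a random single or about a random pair vertex. The two distributions of its transcript have total variation distance at most $4\ell^2/d+q/(\ell d)+o(1)$.
\end{claim}
\begin{proof}
We may assume that no query is repeated.

\paragraph{Passing to a Forest of Blocks} Generate the graph during the run. When a vertex of a block is first queried, draw the partners of all unmatched stubs of that block. When the algorithm names an identifier that has not appeared, draw the vertex that carries it. There are $O(d^4)$ draws, and the blocks that they touch contain $O(d^6)$ stubs and vertices in total. Each draw is thus within distance $O(d^6/N)$ of an \emph{ideal} draw. An ideal draw creates a new block, whose type follows the original proportions of stubs on the relevant side (or of vertices, for a new identifier).

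So, at a total cost of $O(d^{10}/N)=o(1)$, we may assume that all draws are ideal. The blocks then form an infinite random forest. Each vertex has exactly $d$ neighbors, in uniformly random order, and it receives a random unused identifier when first returned. Naming a new identifier starts an independent tree.

\paragraph{Hiding One Branch} Deleting the questioned vertex $v$ splits its component into $d$ independent \emph{branches}, one for each entry of its list. If $v$ is a pair vertex, let $i$ be the entry that holds its partner. If $v$ is a single, choose $i$ uniformly and independently. In both cases $i$ is uniform, and everything outside branch $i$ has the same distribution. Stop the run if it is about to make its $(\ell+1)$-st query to a vertex of branch $i$.

Consider the $j$-th query in branch $i$, for $j\le\ell$. Given the forest and the history, its answer is uniform among at least $d-j+1$ neighbors, of which at most $j$ have been seen. So, except with probability $\sum_{j\le\ell}j/(d-j+1)\le2\ell^2/d$, all these queries return new vertices. Each of the two stopped runs is therefore within distance $2\ell^2/d$ of the stopped run in which branch $i$ always answers with a random unused identifier. Hence they are within distance $4\ell^2/d$ of each other.

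Finally, when $v$ is a single, $i$ is independent of the unstopped run, and at most $q/\ell$ branches receive more than $\ell$ queries. In that case the run is stopped with probability at most $q/(\ell d)$. Adding these terms proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Run the LCA on the random graph. Let $\delta$ be the probability of YES at a random single, minus the probability of YES at a random pair vertex. By Claim~\ref{clm:bias} and the correctness of the LCA, $\delta\ge0.007\cdot0.999-0.001-o(1)>0.005$.

Let $\ell=\lfloor\sqrt d/100\rfloor$ and $q=\lfloor\ell d/1000\rfloor=\Theta(\Delta^{3/2})$. Suppose that for every graph and vertex, the LCA exceeds $q$ queries with probability less than $0.001$. Cutting it off after $q$ queries changes each of the two probabilities by less than $0.001$. Apply Claim~\ref{clm:indist} for each value of the random string. We get $\delta\le0.002+0.0004+0.001+o(1)<0.005$, a contradiction.
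\end{proof}

\end{document}
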